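\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper, margin=0.9in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Sha}{\mathrm{III}}
\DeclareMathOperator{\Gal}{Gal}
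\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[On the Selmer converse at the characteristic]{On the Selmer converse\\ at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove an identity theorem for the (non-Noetherian) Iwasawa algebras of abelian pro-$p$ groups of finite exponent. We then use it to prove the Birch and Swinnerton-Dyer conjecture for every elliptic curve over a global function field of characteristic $p$ whose $p^\infty$-Selmer group has corank one.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, $k$ a global function field of characteristic $p$ and $E$ an elliptic curve over $k$. By work of Artin and Tate \cite{tate}, Milne \cite{milne75} and Kato and Trihan \cite{kt}, the full Birch and Swinnerton-Dyer conjecture holds for $E$ as soon as $\Sha(E/k)[p^\infty]$ is finite. This is automatic if the $p^\infty$-Selmer group has corank zero. In corank one, however, one must show that the Selmer group is accounted for by a rational point, and not by a copy of $\QQ_p/\ZZ_p$ in $\Sha(E/k)$. Such a point exists if $L(E/k,s)$ has a simple zero at $s=1$ (see Qiu \cite{qiu}, and the earlier work of Ulmer \cite{ulmer} for $p>3$). But the corank is the dimension of an eigenspace of Frobenius, whereas the order of the zero is the dimension of the generalised eigenspace, and the results of Trihan and Wuthrich \cite{tw} and Trihan and Yasuda \cite{ty} show only that this order is odd. Over $\QQ$, the corresponding `converse problem' was solved under additional hypotheses by Skinner \cite{skinner} and Zhang \cite{zhang}, and a complete solution has recently been announced by OpenAI (see \cite{oa} and \cite{bt}). These arguments rely on two-dimensional $p$-adic Galois representations, which $E$ does not provide at the characteristic.

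In this article we solve the converse problem at the characteristic. We show that if the $p^\infty$-Selmer group of $E$ has corank one, then $E(k)$ has rank one, $L(E/k,s)$ has a simple zero at $s=1$ and $\Sha(E/k)$ is finite (see Theorem \ref{main}). There is no restriction on $p$, on $k$ or on the reduction of $E$, and we know of no earlier result of this kind in the literature. We thereby obtain new cases of the Tate conjecture for elliptic surfaces and, in characteristic two, a lower bound for the proportion of elliptic curves that satisfy the Birch and Swinnerton-Dyer conjecture (see Corollary \ref{cor}).

The algebraic input concerns measures on an abelian pro-$p$ group of finite exponent. We show that if a measure is non-zero somewhere on each finite index subgroup of the character group, then it is non-zero at a character that any given finite set of measures cannot distinguish, modulo $p^n$, from the trivial character (see Theorem \ref{identity}). This turns an archimedean non-vanishing result, which carries no $p$-adic information, into one with prescribed congruences.

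We apply this to the anticyclotomic characters of order dividing $p^4$ that ramify above a single place. There are infinitely many of these in characteristic $p$, and yet one finitely generated module controls the Selmer groups of all the associated twists of $E$. If the basic Heegner point were torsion, we would obtain twists with bounded $p$-primary Tate-Shafarevich groups whose Heegner points have infinite order and are divisible by arbitrarily large powers of $p$. This contradicts the formulas of Qiu and of Kato and Trihan for those twists.

\section{Measures on groups of finite exponent}\label{algebra}

Throughout this section $G$ is an abelian profinite group of exponent dividing $p^m$. We fix a primitive $p^m$-th root of unity $\zeta$, set $\cO := \ZZ_p[\zeta]$, $\lambda := \zeta-1$ and $\Lambda := \cO[[G]]$, and write $V$ for the group of continuous characters of $G$.

We regard elements of $\Lambda$ both as measures on $G$ and as functions $V\to\cO$. A function belongs to $\Lambda$ precisely when its restriction to each finite subgroup of $V$ is an $\cO$-linear combination of characters. The compact topology of $\Lambda$ is that of pointwise convergence on $V$.

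\subsection{Functions with finitely many values}

We set $Z := \ZZ/p^m\ZZ$ and represent its elements by integers $t$ with $0\le t<p^m$. If $R$ is a torsion-free $\cO$-module, we identify an element $\sum_t c_t[t]$ of $R[Z^d]$ with the function $a\mapsto \sum_t c_t\zeta^{a\cdot t}$ on $Z^d$. We define
\[ B := \Bigl\{ \sum_t c_t[t]\in\cO[Z] : \sum_t tc_t\in p^m\cO\Bigr\}\quad\text{and}\quad B_d := B^{\otimes d}\subseteq \cO[Z^d].\]
These are $\cO$-subalgebras, since $B$ is the inverse image of the constants under the ring homomorphism $\cO[Z]\to(\cO/p^m)[\epsilon]/(\epsilon^2)$ that sends $[t]$ to $1+t\epsilon$.

\begin{lemma}\label{rigid} Let $\varphi_d\in B_d$ be given for every $d\ge1$. Assume that the values of all the functions $\varphi_d$ lie in a single finite set, and that setting any one variable of $\varphi_{d+1}$ equal to zero gives $\varphi_d$. Then $\varphi_1$ is constant.
\end{lemma}

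\begin{proof} By Lagrange interpolation, there is an integer $c$, independent of $d$, such that the indicator function of each level set of $\varphi_d$ lies in $p^{-c}\cO[Z^d]$. By Fourier inversion its coefficients $b_t$ also lie in $\ZZ[1/p,\zeta]$. As $\QQ(\zeta)$ has only one prime above $p$, the numbers $p^cb_t$ are therefore algebraic integers. Parseval's identity gives $\sum_t|\iota(b_t)|^2\le1$ for every embedding $\iota:\QQ(\zeta)\to\CC$, whilst the mean over $\iota$ of $|\iota(x)|^2$ is at least $1$ for any non-zero algebraic integer $x$. Hence at most $p^{2c}$ of the $b_t$ are non-zero. It follows that the number of non-zero coefficients of $\varphi_d$ is bounded by an integer $N$ independent of $d$.

Given $d$, we choose $d'>dp^{mN}$. There are then $d$ indices $i_1,\dots,i_d$ such that $t_{i_1}=\dots=t_{i_d}$ for every $t$ that occurs in $\varphi_{d'}$. Setting the other variables equal to zero, we find that $\varphi_d=\sum_{t\in Z}c_t[t,\dots,t]$, where necessarily $\sum_tc_t[t]=\varphi_1$. The linear form $[t]\mapsto t$ maps $B$ into $p^m\cO$. Applying it to the last $d-1$ factors of $B_d$ gives $t^{d-1}c_t\in p^{m(d-1)}\cO$. Since $d$ is arbitrary, $c_t=0$ whenever $t\ne0$.
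\end{proof}

\subsection{Limits of translations}

We fix an ultrafilter $\fu$ on $V$ that contains every subgroup of finite index, and set $\cR:=\End_\cO(\Lambda)$. Since $\Lambda$ is compact and stable under translation, for each $a\in Z$ we can define $U(a)\in\cR$ by
\[ (U(a)g)(\chi):=\lim_{\psi\to\fu}g(\chi\psi^a)\qquad(g\in\Lambda,\ \chi\in V).\]
We write $\mathcal{S}$ for the monoid generated by these operators, and note that $U(0)=1$.

\begin{proposition}\label{limits} The operators $U(a)$ have the following properties.
\begin{itemize}
\item[(i)] The function $a\mapsto U(a)$ belongs to $\cR\otimes_\cO B$. In particular, $\mathcal{S}\subseteq1+\lambda\cR$.
\item[(ii)] Let $I$ be a closed $\cO$-submodule of $\Lambda$ for which $\Lambda/I$ is torsion-free. If the set $\{\sigma I:\sigma\in\mathcal{S}\}$ is finite, then $U(a)I=I$ for every $a$.
\end{itemize}
\end{proposition}

\begin{proof} To prove claim (i), we let $e_{\psi,t}\in\cR$ be restriction of measures to the open set $\psi^{-1}(\zeta^t)$, and let $e_t$ be the pointwise limit of $e_{\psi,t}$ along $\fu$. Then $U(a)=\sum_t\zeta^{at}e_t$. For $g\in\Lambda$ and an open and closed subset $Y$ of $G$, the map
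\[ V\to\cO/p^m,\qquad\psi\mapsto\sum_t t\cdot g\bigl(Y\cap\psi^{-1}(\zeta^t)\bigr)\]
is a homomorphism to a finite group, and so its kernel belongs to $\fu$. Hence $\sum_tte_t\in p^m\cR$. This proves claim (i), since $B$ contains $p^m[1]$ and each element $[t]-t[1]$.

To prove claim (ii) we write $\Lambda=I\oplus J$, as we may since torsion-free compact $\cO$-modules are projective. For $\sigma\in\mathcal{S}$ we write $\sigma_I:I\to I$ and $\sigma_J:I\to J$ for the components of $\sigma|_I$. By claim (i) the map $\sigma_I$ is bijective. Thus $\sigma I$ is the graph of $\Phi_\sigma:=\sigma_J\sigma_I^{-1}$, and so there are only finitely many maps $\Phi_\sigma$.

Now take $\sigma(a):=U(a_1)\cdots U(a_d)$ for $a\in Z^d$. The function $\sigma(a)_I$ lies in $1+\End_\cO(I)\otimes\mathfrak{a}$, where $\mathfrak{a}$ is the ideal of functions in $B_d$ that vanish at $0$. As $B_d$ is local and finite over $\cO$, a power of $\mathfrak{a}$ lies in $pB_d$. The geometric series for $\sigma(a)_I^{-1}$ thus converges in $\End_\cO(I)\otimes B_d$, and so $\Phi_{\sigma(a)}$ lies in $\Hom_\cO(I,J)\otimes B_d$. For any $g\in I$ and $\chi\in V$, we can therefore apply Lemma \ref{rigid} to the functions $\varphi_d(a):=(\Phi_{\sigma(a)}g)(\chi)$. This shows that $\Phi_{U(a)}=\Phi_{U(0)}=0$, as required.
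\end{proof}

\subsection{The identity theorem}

The next result is the only one from this section that we use later.

\begin{theorem}\label{identity} Let $f$ be an element of $\Lambda$ that does not vanish identically on any subgroup of $V$ of finite index. Then for every finite subset $\mathcal{M}$ of $\Lambda$ and every natural number $n$ there exists $\chi\in V$ such that
\[ f(\chi)\ne0\quad\text{and}\quad M(\chi)\equiv M(1)\pmod{p^n}\ \text{ for all }M\in\mathcal{M}.\]
\end{theorem}

\begin{proof} By hypothesis we can choose $\fu$ so that it also contains the set $\{\chi:f(\chi)\ne0\}$. For $\rho\in\mathcal{S}$ we set
\[ \cU_\rho:=\{\chi\in V:(\rho M)(\chi)\equiv M(1)\ (\mathrm{mod}\ p^n)\text{ for all }M\in\mathcal{M}\},\]
and write $I_\rho$ for the set of elements of $\Lambda$ that vanish on $\cU_\rho$. This is a closed submodule with torsion-free quotient, and we must show that $f\notin I_1$.

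The finitely many elements $U(a)-1$ of $\lambda\cR$ generate a finite subring of $\cR/p^n\cR$. The image of $\mathcal{S}$ in $\cR/p^n\cR$ is therefore a finite group, of order $N$ say, and $I_\rho$ depends only on the image of $\rho$ in this group.

We claim that $\sigma I_\rho=I_{\sigma\rho}$ for $\sigma=U(a)$. If $\chi\in\cU_{\sigma\rho}$, then $\chi\psi^a\in\cU_\rho$ for all $\psi$ in some member of $\fu$, and so $\sigma I_\rho\subseteq I_{\sigma\rho}$. Repeating this gives
\[ \sigma^NI_\rho\subseteq\sigma^{N-1}I_{\sigma\rho}\subseteq I_\rho.\]
The operator $\sigma^N-1$ thus maps $I_\rho$ into $I_\rho\cap\lambda\Lambda=\lambda I_\rho$, so that $\sigma^NI_\rho=I_\rho$. Both inclusions are therefore equalities and, as $\sigma$ is injective, the claim follows.

In particular, $\rho I_1=I_\rho$ takes only finitely many values. Proposition \ref{limits}(ii) now implies that $I_\rho=I_1$ for all $\rho$. We take $\rho=U(1)^{N-1}$. Then for each $M\in\mathcal{M}$ one has
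\[ \lim_{\psi\to\fu}(\rho M)(\psi)=(U(1)^NM)(1)\equiv M(1)\pmod{p^n},\]
and so $\cU_\rho$ belongs to $\fu$. It therefore contains a character at which $f$ is non-zero, and hence $f\notin I_\rho=I_1$.
\end{proof}

\begin{remark} The zeros of measures on such groups have been studied by Kriz and Nordentoft \cite{kn}, who show that finitely many translates of the set on which a non-zero measure has least valuation cover $V$. Theorem \ref{identity} addresses a different question, since $f$ may be highly divisible by $p$ at all of the characters that it allows. The use of Parseval's identity in Lemma \ref{rigid} is modelled on the classical proof of Higman's theorem on torsion units in group rings.
\end{remark}

\section{Elliptic curves over global function fields}

In the rest of the article $k$ is a global function field of characteristic $p$ with constant field $\FF_q$, and $E$ is an elliptic curve over $k$. We fix embeddings of $\overline{\QQ}$ into $\CC$ and $\overline{\QQ}_p$, normalise $\ord_p$ by $\ord_p(p)=1$, and write $|v|$ for the order of the residue field of a place $v$. We use without further comment that, if $E$ is non-isotrivial, then its geometric $\ell$-adic monodromy is Zariski dense in $\mathrm{SL}_2$ for $\ell\ne p$.

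\subsection{Non-vanishing of twists}

We need two results on $L$-functions. The first is closely related to Ulmer's results \cite{ulmer} for $p>3$. To cover every $p$, we prove it by Katz's method of moments and Larsen's alternative (cf. \cite{katz}).

\begin{lemma}\label{quadratic} Assume that $E$ is non-isotrivial and has root number $-1$. Let $\infty$ be a place of $k$ and $\mathcal{L}/k_\infty$ a separable quadratic field extension over which $E$ has split multiplicative reduction. Then, for every sufficiently large prime $n$, the field $k_n:=k\FF_{q^n}$ has a geometric separable quadratic extension $K$ with the following properties.
\begin{itemize}
\item[(i)] The completion of $K$ at $\infty$ is $\mathcal{L}\FF_{q^n}$, and all other bad places of $E$ split in $K/k_n$.
\item[(ii)] The function $L(E/K,s)/L(E/k,s)$ is non-zero at $s=1$.
\end{itemize}
\end{lemma}

\begin{proof} Let $\gamma$ be the standard Gaussian measure. Since polynomials are dense in $L^2((1+t^2)\gamma)$, there is a real polynomial $R$ with
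\begin{equation}\label{gauss} \int t(t-1)R(t)^2\,d\gamma(t)<0.\end{equation}
We fix an even integer $J>\max(4,2+2\deg R)$.

For a function $g$ we consider the equation $y^2=g$ if $p$ is odd, and $y^2+y=g$ if $p=2$. Let $S$ consist of the bad places and one good place $w_0$. We choose $g_0\in k$ whose equation defines $\mathcal{L}$ at $\infty$, is split at the other bad places and is ramified at $w_0$. By Hensel's lemma there is an effective divisor $\mathfrak{m}$ with support $S$ such that, over every $k_n$, all $g\equiv g_0\pmod{\mathfrak{m}}$ define the same local algebras above $S$ as $g_0$. We take an effective divisor $D$ of large degree that is disjoint from $S$, and consider the affine space $\cP:=g_0+H^0(D-\mathfrak{m})$. For $Q=q^n$ and $g\in\cP(\FF_Q)$, the equation defines a geometric quadratic extension $K_g/k_n$, and hence a twist $E_g$ of $E$.

By generic base change and \cite{deligne}, the groups $H^1$ of the middle extensions of the Tate modules of the $E_g$ form a lisse sheaf on a dense open subset $\cP^\circ$ of $\cP$. This sheaf is orthogonal and pure of weight zero, of rank $N$ say, and its Frobenius elements $\vartheta_g$ satisfy $L(E_g/k_n,s)=\det(1-Q^{1-s}\vartheta_g)$. Let $\mathcal{G}\subseteq\mathrm{O}_N$ be its geometric monodromy group. We claim that $\mathcal{G}$ contains $\mathrm{SO}_N$.

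Let $U$ be the complement of $S$, $D$ and the poles of $g_0$ in the curve of $k$. The trace of $\vartheta_g$ is rational, and
\[ \Tr\vartheta_g=-Q^{-1}\sum_{x\in U(\FF_Q)}a_x\,\eta(g(x))+O(Q^{-1/2}).\]
Here $a_x$ is the trace of Frobenius of $E$ at $x$, and $\eta$ is the quadratic character of $\FF_Q$ (with $\eta(0)=0$) if $p$ is odd, and $(-1)^{\Tr_{\FF_Q/\FF_2}}$ if $p=2$. For $g$ uniform in $\cP(\FF_Q)$, any $J$ of the values $g(x)$ are independent and uniform, by Riemann-Roch. The terms $Q^{-1}a_x\eta(g(x))$ have mean zero and size $O(Q^{-1/2})$, and the sum of their variances tends to $1$ by \cite{deligne}. As $n\to\infty$, the moments of their sum of order at most $J$ therefore tend to those of $\gamma$. By H\"older's inequality, the same holds for the moments of $\Tr\vartheta_g$ on $\cP^\circ(\FF_Q)$ of order less than $J$.

It follows from \cite{deligne} that the $\mathcal{G}$-invariants in the second and fourth tensor powers of the standard representation have dimensions $1$ and $3$. So the standard representation and its exterior square $\mathfrak{so}_N$ are both irreducible under $\mathcal{G}$. Hence $\mathcal{G}$ is finite or contains $\mathrm{SO}_N$. In the first case its normaliser in $\mathrm{O}_N$ is finite, and so every $\Tr\vartheta_g$ is a rational integer. This contradicts (\ref{gauss}), because $t(t-1)R(t)^2\ge0$ on $\ZZ$, and so the claim is proved.

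Now let $n$ be a large prime. Then every $K_g$ has property (i). The root number of $E/K_g$ is $-1$, since $\infty$ contributes $-1$ and the other bad places contribute in equal pairs. That of $E/k_n$ is also $-1$, since $n$ is odd. Thus $\det(-\vartheta_g)=1$ for all $g\in\cP^\circ(\FF_Q)$. By Deligne's equidistribution theorem (see \cite[Chap. 9]{ks}), the $\vartheta_g$ become equidistributed in the component of the compact orthogonal group that contains $-1$. Almost no element of this component has the eigenvalue $1$, and so $L(E_g/k_n,1)\ne0$ for some $g$. Finally, the value of $L(E/k_n,s)/L(E/k,s)$ at $s=1$ is the product of the values of a fixed non-zero polynomial at the primitive $n$-th roots of unity, which is non-zero for large $n$.
\end{proof}

For the second result we fix a geometric separable quadratic extension $K/k$, and a place $v$ of good reduction that splits in $K$ as $\fp\bar\fp$. We set $\fG:=\Ad_K^\times/K^\times\Ad_k^\times$ and write $V_0$ for the group of characters of $\fG$ that are unramified outside $v$ and have order dividing $p^4$. The proof uses the explicit formula in the manner of Brumer \cite{brumer}.

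\begin{lemma}\label{anticyclotomic} Assume that $E$ is non-isotrivial and that $E/K$ has root number $-1$. Then every subgroup $W$ of finite index in $V_0$ contains a character $\chi\ne1$ for which $L(E/K,\chi,s)$ has a simple zero at $s=1$.
\end{lemma}

\begin{proof} After shrinking $W$, we can assume that its elements are trivial at the bad places. For $\chi\in W$, a comparison of local constants shows that the root number of $L(E/K,\chi,s)$ is $-\epsilon(\chi)^2$. As $\chi^{-1}$ is the conjugate of $\chi$ under $\Gal(K/k)$, this function is self-dual and $\epsilon(\chi)^2=\epsilon(\chi)\epsilon(\chi^{-1})=1$. Its order of vanishing $r_\chi$ at $s=1$ is therefore odd.

Let $G_j$ be the quotient of $\fG$ by the unit ideles that are congruent to $1$ modulo $v^j$. Let $W_j$ consist of the elements of $W$ that factor through $G_j$, and let $H_j\subseteq G_j$ be its annihilator. The map $(\cO_\fp/\fp^j)^\times\to G_j$ has bounded kernel and cokernel, and $G_j^{p^4}$ has index at most $[V_0:W]$ in $H_j$. Since we are in characteristic $p$, it follows that
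\begin{equation}\label{sizes} |H_j|\ll|v|^{j/16},\qquad|G_j[2]|\ll|v|^{j/2}\qquad\text{and}\qquad|W_j|\to\infty.\end{equation}
Note also that $H_j$ maps into $H_{j'}$ if $j'\le j$.

We call a prime $\fP\nmid v$ of $K$ split if $\fP\ne\bar\fP$. We claim that split primes $\fP$ and $\fP'$ of degree $d<j\deg v$ with the same class in $G_j$ are equal. Indeed, dividing the relation between their classes by its conjugate gives $\beta\in K^\times$ with divisor $\fP+\bar\fP'-\fP'-\bar\fP$ and $\beta\equiv1\pmod{\fp^j\bar\fp^j}$. If $\beta\ne1$, then $\beta-1$ has more zeros than poles. Thus $\beta=1$, and so $\fP=\fP'$.

We now take $n$ large, set $D:=n\deg v$ and let $d\le7D/4$. We apply the claim with $j$ the least integer for which $j\deg v>d$. The number of split primes of degree $d$ with class in $H_n$ is then at most $|H_j|\ll q^{d/16}$ if $j\le n$, and is $O(|H_n||v|^{j-n})=O(q^{d-15D/16})$ otherwise. In both cases it is $O(q^{13d/28})$. In the same way, (\ref{sizes}) shows that the number of split primes of degree $d/2$ whose square has class in $H_n$ is $O(q^{9d/32})$.

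For $\chi\in W_n$ one has $L(E/K,\chi,s)=\prod_{\theta}(1-q^{1-s}e^{i\theta})$, where $\theta$ runs over at most $4D+O(1)$ real numbers, and
\[ \sum_\theta e^{id\theta}=-q^{-d/2}\sum_{l\deg\fP=d}\deg\fP\cdot t(\fP^l)\chi(\fP)^l.\]
Here $t(\fP^l)\in[-2,2]$ is the normalised trace of the $l$-th power of Frobenius. We average this identity over $W_n$. By the above bounds, the split primes with $l\le2$ contribute $O(dq^{-d/28})$. The same bound holds trivially for the terms with $l\ge3$, for the inert primes with $l=2$, and for the primes that ramify over $k$ or divide $v$. The remaining terms occur only for even $d$, and come from the inert places $w$ of $k$ of degree $d/2$. At such a place of good reduction $t(\fP)=(t(w)^2-1)-1$, where $t(w)^2-1$ is the trace on the symmetric square. By \cite{deligne}, these terms contribute $1+O(q^{-d/4})$.

Finally we set $T:=\lfloor7D/4\rfloor$. The Fej\'er kernel $\sum_{|d|<T}(1-|d|/T)e^{id\theta}$ is non-negative and equals $T$ at $\theta=0$. Summing it over $\theta$ and averaging gives
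\[ \frac{1}{|W_n|}\sum_{\chi\in W_n}r_\chi\le\frac{4D+T/2+O(1)}{T}=\frac{39}{14}+o(1).\]
As $39/14<3$ and $|W_n|\to\infty$, some $\chi\ne1$ has $r_\chi=1$.
\end{proof}

\subsection{The converse theorem}

\subsubsection{Statement of the main results}

For an abelian variety $A$ over $k$ we use flat cohomology to define
\[ \Sel(A/k):=\ker\Bigl(H^1(k,A[p^\infty])\to\prod_wH^1(k_w,A)\Bigr).\]
This is an extension of $\Sha(A/k)[p^\infty]$ by $A(k)\otimes\QQ_p/\ZZ_p$, and we write $s(A/k)$ for its $\ZZ_p$-corank.

\begin{theorem}\label{main} Let $E$ be any elliptic curve over a global function field $k$ of characteristic $p$. If $s(E/k)\le1$, then
\[ \rank E(k)=\ord_{s=1}L(E/k,s)=s(E/k),\]
the group $\Sha(E/k)$ is finite, and the Birch and Swinnerton-Dyer formula for the leading term of $L(E/k,s)$ at $s=1$ holds.
\end{theorem}

We record two consequences, in the second of which $\zeta_k$ denotes the zeta function of $k$.

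\begin{corollary}\label{cor} \
\begin{itemize}
\item[(i)] If $s(E/k)\le1$, then the minimal elliptic surface of $E$ has finite Brauer group and satisfies the Tate conjecture.
\item[(ii)] Let $p=2$, and count elliptic curves over $k$ by height as in \cite{achenjang}. Then those that satisfy the full Birch and Swinnerton-Dyer conjecture have lower density at least $1-\frac23\zeta_k(2)\zeta_k(10)$.
\end{itemize}
\end{corollary}

For $k=\FF_q(t)$ the bound in claim (ii) is positive if $q\ge4$, and tends to $1/3$ as $q\to\infty$. The rest of the article is devoted to proving these results.

\subsubsection{Preliminaries on leading terms}

Let $A$ be an abelian variety over $k$, and $S$ a finite non-empty set of places that contains its bad places. We choose Haar measures $\mu_w$ on $\Lie(A)(k_w)$ that give volume one to the N\'eron lattice for $w\notin S$. They induce measures on the groups $A(k_w)$ and a product measure $\mu$, and the rational number
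\[ \Omega_S(A):=\mu\bigl(\Lie(A)(\Ad_k)/\Lie(A)(k)\bigr)^{-1}\prod_{w\in S}\mu_w(A(k_w))\]
does not depend on the choices. We divide N\'eron-Tate heights by $\log q$, so that they and the regulator $\Reg(A)$ are rational. We write $L_S^*(A)$ for the leading coefficient of the $S$-truncated $L$-function in the variable $(s-1)\log q$.

Kato and Trihan \cite{kt} prove that
\begin{equation}\label{inequalities} \rank A(k)\le s(A/k)\le\ord_{s=1}L(A/k,s).\end{equation}
They also prove that, if $\Sha(A/k)[p^\infty]$ is finite, then these three numbers are equal, $\Sha(A/k)$ is finite and
\begin{equation}\label{bsd} L_S^*(A)=\frac{|\Sha(A/k)|\cdot\Reg(A)\cdot\Omega_S(A)}{|A(k)_{\rm tor}|\cdot|A^\vee(k)_{\rm tor}|}.\end{equation}

Theorem \ref{main} is therefore known if $s(E/k)=0$. It is also known if $E$ is isotrivial, since constant elliptic curves have finite Tate-Shafarevich groups \cite{milne68}. In the remaining case we must show that $E(k)$ is infinite.

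If $j(E)=j_0^p$ with $j_0\in k$, then $E$ is a quadratic twist of the Frobenius twist of a curve with invariant $j_0$, and so is isogenous to a curve with invariant $j_0$. We can thus assume that $j(E)\notin k^p$. By \cite{ty}, the numbers $s(E/k)$ and $\ord_{s=1}L(E/k,s)$ have the same parity, and so the root number is $-1$. Lemma \ref{quadratic} therefore applies at a pole $\infty$ of $j(E)$. For the resulting field $K$, the Weil restriction $\Res_{K/k}E$ is isogenous to $E\times A'$ with $L(A'/k,1)\ne0$. By (\ref{inequalities}), neither the rank nor the Selmer corank of $E$ changes on passing from $k$ to $K$. Over $K$ the reduction at $\infty$ is split multiplicative. After applying Lemma \ref{quadratic} a second time and renaming the fields, it is enough to show that $E(K)$ is infinite in the following situation.

\begin{hypothesis}\label{hyp} One has $j(E)\notin k^p$, and $E$ has split multiplicative reduction at a place $\infty$ of $k$. The extension $K/k$ is geometric, separable and quadratic, $\infty$ does not split in it, and all other bad places do. Finally, $s(E/K)=1$.
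\end{hypothesis}

We assume this from now on. If $L$ is a separable algebraic extension of $k$, or the completion of a finite such extension, then
\begin{equation}\label{notorsion} E(L)[p]=0.\end{equation}
Indeed, a point of order $p$ would give an \'etale isogeny of degree $p$ whose dual is Frobenius, whereas $j(E)\notin L^p$.

\subsubsection{Preliminaries on Heegner points}

We first recall the main result of Qiu \cite[\S1.2]{qiu}. Let $\mathbb{B}$ be the quaternion algebra over $\Ad_k$ that ramifies only at $\infty$, with a fixed embedding of $\Ad_K$, and let $J_I$ be the Jacobians of the associated modular curves. By Drinfeld's theorem \cite{drinfeld}, $\pi:=\varinjlim_I\Hom(J_I,E)\otimes\QQ$ is non-zero. It is an irreducible self-dual representation of $\mathbb{B}^\times$ with trivial central character. Its component $\pi_\infty$ is trivial, and its other components are those of the automorphic representation of $E$.

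Evaluation at a fixed CM point, with the Hodge class as base point, gives a linear map $P:\pi\to E(K^{\rm ab})\otimes\QQ$. It is equivariant for $\Ad_K^\times$, acting on the target through the reciprocity map. For each $\phi$ the points $P(\pi(g)\phi)$, with $g\in\mathbb{B}^\times$, have a common denominator, because a multiple of $\phi$ defines a morphism from a modular curve to $E$.

We give $\fG$ volume one and, for a character $\chi$ of $\fG$, set $P_\chi(\phi):=\int_\fG\chi(\sigma)\sigma P(\phi)\,d\sigma$. We write $h$ for the height pairing relative to $K$, extended bilinearly, and $L'(\chi)$ for the algebraic number $L'(E/K,\chi,1)/\log q$. For $\phi=\otimes_w\phi_w$, Qiu's formula states that
\begin{equation}\label{gz} h\bigl(P_\chi(\phi),P_{\chi^{-1}}(\phi)\bigr)=C_0\,L'(\chi)\prod_w\beta_w(\phi_w,\chi_w),\end{equation}
where
\[ \beta_w(\phi_w,\chi_w):=\frac{c_w}{L(1/2,\pi_w,\chi_w)}\int_{K_w^\times/k_w^\times}(\pi_w(t)\phi_w,\phi_w)\chi_w(t)\,dt.\]
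The constants $C_0$ and $c_w$ are non-zero and independent of $\phi$ and $\chi$. For almost all $w$, the term $\beta_w$ equals $1$ for the distinguished spherical vector and every unramified $\chi_w$.

For each $w$ the quadratic form $\beta_w(\cdot,1)$ is non-zero. This is clear if $w=\infty$. At the other non-split places $\pi_w$ is an unramified principal series, and so contains a non-zero $K_w^\times$-fixed vector. At split places it follows from (\ref{kirillov}) below. We can therefore fix $\phi=\otimes_w\phi_w$ in $\pi$ and a finite set $\Sigma$ of places of $k$, containing the bad places, such that $\beta_w(\phi_w,1)\ne0$ for $w\in\Sigma$, and $\beta_w(\phi_w,\chi_w)=1$ for $w\notin\Sigma$ and $\chi_w$ unramified.

We next fix a place $v\notin\Sigma$ of ordinary reduction that splits in $K$ as $\fp\bar\fp$. We write $\alpha\in\ZZ_p^\times$ for the unit root of Frobenius at $v$, and $e$ for the number of rational points on the reduction. The group $V_0$ has only finitely many unramified elements. It therefore has a subgroup $V$ of finite index whose elements are trivial at all places above $\Sigma$, and in which every $\chi\ne1$ has conductor $(\fp\bar\fp)^{c(\chi)}$ with $c(\chi)\ge1$.

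We let $\cK/K$ be the extension with character group $V$, and use the notation of \S\ref{algebra} with $G=\Gal(\cK/K)$ and $m=4$. This extension is totally ramified at $\fp$ and $\bar\fp$, unramified elsewhere, and totally split above $\Sigma$. The letter $F$ will always denote a finite extension of $K$ in $\cK$, and $E^1(F)$ the group of points in $E(F)$ that reduce to zero at both places above $v$.

The next result is a version of the regularised Heegner points of Bertolini and Darmon \cite{bd}. Local calculations of the same kind occur over number fields, for example in \cite{disegni}.

\begin{proposition}\label{heegner} There is a norm compatible family of elements $y_F\in E^1(F)\otimes\ZZ_p$ with the following properties. For $\chi\in V$ factoring through $\Gal(F/K)$, set
\[ Y_\chi:=\sum_{\sigma\in\Gal(F/K)}\chi(\sigma)\sigma y_F\quad\text{and}\quad f(\chi):=h(Y_\chi,Y_{\chi^{-1}}).\]
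\begin{itemize}
\item[(i)] The function $f$ belongs to $\Lambda$.
\item[(ii)] There is a constant $C\in\overline{\QQ}^\times$ such that $f(\chi)=C\alpha^{-2c(\chi)}|v|^{c(\chi)}L'(\chi)$ for all $\chi\ne1$.
\end{itemize}
\end{proposition}

\begin{proof} We identify $\mathbb{B}_v^\times$ with $\mathrm{GL}_2(k_v)$ so that $K_v^\times$ is the diagonal torus. We fix a uniformiser $\varpi$ and an additive character $\psi$ of conductor $\cO_v$, and realise $\pi_v\otimes\CC$ in its Kirillov model so that the normalised spherical function $\xi^\circ$ lies in $\pi_v$. For $n\ge1$ we set
\[ \xi_n:=\alpha^{-n}\,\pi_v\begin{pmatrix}\varpi^n&1\\0&1\end{pmatrix}\Bigl(\xi^\circ-\alpha^{-1}\pi_v\begin{pmatrix}\varpi^{-1}&0\\0&1\end{pmatrix}\xi^\circ\Bigr).\]
Explicitly, $\xi_n(a)=|v|^{-n}\psi(a)(\alpha/|v|)^{\ord_va}$ if $\ord_va\ge-n$, and $\xi_n(a)=0$ otherwise. Hence $\xi_n$ is fixed by $1+\fp^n$, and is the sum of the translates of $\xi_{n+1}$ by $(1+\fp^n)/(1+\fp^{n+1})$.

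Let $\phi_n$ be obtained from $\phi$ by replacing $\phi_v$ by $\xi_n$. After multiplying $\phi$ by an integer, all of the points $P(\phi_n)$ lie in $E(K^{\rm ab})\otimes\ZZ_p$, which is torsion-free by (\ref{notorsion}). We fix an open group of unit ideles away from $v$ that fixes $\phi$, and let $\fG_n\subseteq\fG$ be the image of its product with $1+\fp^n$. Then $\fG_n$ fixes $P(\phi_n)$, and its index divides $[\fG:\fG_1]|v|^n$. If $\fG_F$ is the subgroup of $\fG$ that fixes $F$, then for all large $n$ the element
\[ |v|^n\int_{\fG_F}\sigma P(\phi_n)\,d\sigma\]
is independent of $n$ and lies in $[\fG:\fG_1]^{-1}(E(F)\otimes\ZZ_p)$. These elements are norm compatible. We define $y_F$ by multiplying them by $e[\fG:\fG_1]N$, where $N$ annihilates the component groups of $E/K$.

As the bad places split in $\cK$, the integer $N$ also annihilates the component groups of $E/F$. The pairing $h_F:=[F:K]h$ on $E(F)$ therefore takes values in $N^{-1}\ZZ$. Since $f(\chi)=\sum_\sigma\chi(\sigma)h_F(\sigma y_F,y_F)$, this proves claim (i).

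To prove claim (ii), we note that $Y_\chi$ is a fixed multiple of $|v|^nP_\chi(\phi_n)$ for large $n$. The invariant pairing on the Kirillov model of a tempered representation of $\mathrm{PGL}_2$ is a multiple of $\int\xi(a)\xi'(-a)d^\times a$. So, up to a non-zero constant, one has
\begin{equation}\label{kirillov} \int(\pi_v(t)\xi,\xi)\omega(t)\,dt=\omega(-1)\mathcal{Z}(\xi,\omega)\mathcal{Z}(\xi,\omega^{-1}),\qquad\mathcal{Z}(\xi,\omega):=\int\xi(a)\omega(a)\,d^\times a.\end{equation}
We take $\omega=\chi_\fp$ and $n\ge c:=c(\chi)$. Only the elements of valuation $-c$ contribute to $\mathcal{Z}(\xi_n,\omega)$, and so
\[ |v|^n\mathcal{Z}(\xi_n,\omega)=(1-|v|^{-1})^{-1}\alpha^{-c}\mathfrak{g}(\omega),\]
where the Gauss sum $\mathfrak{g}(\omega)$ satisfies $\mathfrak{g}(\omega)\mathfrak{g}(\omega^{-1})=\omega(-1)|v|^c$. In addition, $L(1/2,\pi_v,\chi_v)=1$. Thus $|v|^{2n}\beta_v(\xi_n,\chi_v)$ is a fixed non-zero multiple of $\alpha^{-2c}|v|^c$. The other factors $\beta_w$ in (\ref{gz}) are non-zero and independent of $\chi$, and so the stated formula holds with $C\in\CC^\times$. Finally $C$ is algebraic, since $L'(\chi)\ne0$ for some $\chi\ne1$ by Lemma \ref{anticyclotomic}.
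\end{proof}

\subsubsection{Preliminaries on Selmer modules}

For a finite totally ramified separable extension $L$ of $k_v$, we write $\hat E$ for the formal group of $E$ over $\cO_L$ and $\hat E(L)$ for the kernel of reduction. We set
\[ \mathcal{C}(L):=\hat E(L)\otimes\QQ_p/\ZZ_p\quad\text{and}\quad\mathcal{D}(L):=H^1(L,\hat E[p^\infty]).\]

\begin{lemma}\label{local} Let $L/L'$ be a Galois extension of such fields.
\begin{itemize}
\item[(i)] Restriction identifies $\mathcal{D}(L')$ with $\mathcal{D}(L)^{\Gal(L/L')}$.
\item[(ii)] The Kummer map embeds $\mathcal{C}(L)$ in $\mathcal{D}(L)$ with index at most $e$. The map $\mathcal{C}(L)\to E(L)\otimes\QQ_p/\ZZ_p$ is surjective, with kernel of order at most $e$.
\item[(iii)] If $[L:L']=p$, then the norms from $E(L)$ have index at most $e^2$ in $E(L')$.
\end{itemize}
\end{lemma}

\begin{proof} Claim (i) follows from the Hochschild-Serre spectral sequence, since the infinitesimal groups $\hat E[p^n]$ have no non-zero points over a field.

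For claim (ii), the Kummer sequence and the connected-\'etale sequence identify $\hat E(L)/p^n$ with the subgroup $H^1(\cO_L,\hat E[p^n])$ of $H^1(L,\hat E[p^n])$. By flat duality \cite[III, \S\S6--7]{adt}, the quotient is dual to $H^1(\cO_L,\hat E[p^n]^D)$. As $v$ is ordinary, the Cartier dual $\hat E[p^n]^D$ is the \'etale quotient of $E[p^n]$, and so this group has order at most $e$. We now let $n\to\infty$. The second assertion holds because $\hat E(L)$ has index $e$ in $E(L)$.

For claim (iii) we set $\Gamma:=\Gal(L/L')$. By local duality \cite[III, Th. 7.8]{adt}, the index is $|H^1(\Gamma,E(L))|$, which is at most $e|H^1(\Gamma,\hat E(L))|$. As $\hat E(L)$ is torsion-free, $H^1(\Gamma,\hat E(L))$ is isomorphic to $\mathcal{C}(L)^\Gamma/\mathcal{C}(L')$. By claims (i) and (ii), this has order at most $e$.
\end{proof}

We now enlarge the Selmer group in the manner of Nekov\'a\v r \cite{nekovar}. The purpose is to obtain exact descent, and hence finite generation over a non-Noetherian Iwasawa algebra by Nakayama's Lemma, as is done for the Weil-\'etale cohomology of $\mathbb{G}_m$ by Burns, Daoud and Liang \cite{bdl}.

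We write $\mathsf{S}(F)$ for the group of triples $(z,z_\fp,z_{\bar\fp})$ in $H^1(F,E[p^\infty])\times\mathcal{D}(F_\fp)\times\mathcal{D}(F_{\bar\fp})$ such that $z$ vanishes in $H^1(F_w,E)$ for all $w\nmid v$, and $z_\fp$ and $z_{\bar\fp}$ map to the localisations of $z$. We write $X$ for the Pontryagin dual of $\varinjlim_F\mathsf{S}(F)$.

We also attach the following data to each $\chi\ne1$ in $V$. We let $F_\chi$ be the field cut out by $\chi$, $F'_\chi$ its subfield of index $p$ containing $K$, and $\tau$ a generator of $\Gal(F_\chi/F'_\chi)$. We define
\[ A_\chi:=\ker\bigl(\mathrm{Norm}:\Res_{F_\chi/K}E\to\Res_{F'_\chi/K}E\bigr).\]
Geometrically the norm is a product of sum maps $E^p\to E$. It is therefore smooth, and $A_\chi$ is an abelian variety. Its dimension $r$ is the number of faithful characters $\chi'$ of $\Gal(F_\chi/K)$, and its $L$-function is $\prod_{\chi'}L(E/K,\chi',s)$.

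\begin{proposition}\label{selmer} The module $X$ has the following properties.
\begin{itemize}
\item[(i)] It is finitely generated over $\ZZ_p[[G]]$.
\item[(ii)] There is an element $\Theta\in\ZZ_p[[G]]$ with $\Theta(1)\ne0$ such that, whenever $\chi\ne1$, $\Theta(\chi)\ne0$ and $A_\chi(K)$ is infinite, one has $|\Sha(A_\chi/K)[p^\infty]|\le e^2p^{r\ord_p\Theta(\chi)}$.
\end{itemize}
\end{proposition}

\begin{proof} For $F_0\subseteq F$, restriction gives an isomorphism
\begin{equation}\label{descent} \mathsf{S}(F_0)\cong\mathsf{S}(F)^{\Gal(F/F_0)}.\end{equation}
Indeed, the corresponding statement holds for $H^1(-,E[p^\infty])$ by (\ref{notorsion}), and for $\mathcal{D}$ by Lemma \ref{local}(i). In addition, each place $w\nmid v$ is either totally split, or unramified and of good reduction, so that restriction is injective on $H^1(F_{0,w},E)$.

Let $\mathsf{S}'(F)$ be the subgroup of triples for which $z_\fp\in\mathcal{C}(F_\fp)$ and $z_{\bar\fp}\in\mathcal{C}(F_{\bar\fp})$. By Lemma \ref{local}(ii), it has finite index in $\mathsf{S}(F)$, and maps onto $\Sel(E/F)$ with kernel of order at most $e^2$. By (\ref{descent}) and Hypothesis \ref{hyp}, the module of coinvariants $X_G$ is therefore of the form $\ZZ_p\oplus\bigoplus_{i=1}^d\ZZ/p^{a_i}$. By Nakayama's Lemma for compact modules, lifts $x_0,\dots,x_d$ of the standard generators generate $X$. This proves claim (i).

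For $1\le i\le d$ there is a relation $p^{a_i}x_i=\sum_{j=0}^d\lambda_{ij}x_j$ with $\lambda_{ij}(1)=0$. We set $\Theta:=\det(p^{a_i}\delta_{ij}-\lambda_{ij})_{1\le i,j\le d}$, so that $\Theta(1)\ne0$. We now take $\chi$ as in claim (ii), and set $F:=F_\chi$ and $\nu:=1+\tau+\dots+\tau^{p-1}$. There are maps
\[ \Sel(A_\chi/K)\hookrightarrow\Sel(E/F)[\nu]\leftarrow\mathsf{S}'(F)[\nu]\hookrightarrow\mathsf{S}(F)[\nu].\]
The first is injective by (\ref{notorsion}), the second has kernel and cokernel of order at most $e^2$, and the third has finite cokernel. By (\ref{descent}), the last group is dual to $X_\chi:=X\otimes_{\ZZ_p[[G]]}\ZZ_p[\chi]$. The quotient of $X_\chi$ by $\ZZ_p[\chi]x_0$ has order at most $|\ZZ_p[\chi]/\Theta(\chi)|=p^{r\ord_p\Theta(\chi)}$, and so $X_\chi$ has $\ZZ_p$-rank at most $r$.

On the other hand, $A_\chi(K)$ is an infinite $\ZZ[\chi]$-module, and so has rank at least $r$. All four groups thus have corank $r$, and $\Sha(A_\chi/K)[p^\infty]$ is the quotient of the first by its maximal divisible subgroup. Its order is therefore at most $e^2|(X_\chi)_{\rm tor}|$. Finally, $\ZZ_p[\chi]x_0$ must be free, and so $(X_\chi)_{\rm tor}$ embeds in $X_\chi/\ZZ_p[\chi]x_0$. This proves claim (ii).
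\end{proof}

\subsubsection{The proof of Theorem \ref{main}}

We assume that $E(K)$ is finite and derive a contradiction. By (\ref{notorsion}), the element $Y_1=y_K$ is then zero.

The global and formal Kummer maps combine to give a $G$-equivariant map $\kappa$ from $\varinjlim_FE^1(F)\otimes\QQ_p/\ZZ_p$ to $\varinjlim_F\mathsf{S}(F)$. For $x\in X$ and $y\in E^1(F)\otimes\ZZ_p$, we define $\langle x,y\rangle\in\ZZ_p$ by $x(\kappa(y\otimes a))=\langle x,y\rangle a$ for all $a\in\QQ_p/\ZZ_p$, and we extend $\cO$-linearly in $y$. The functions
\[ M_i(\chi):=\langle x_i,Y_\chi\rangle=\sum_{\sigma}\chi(\sigma)\langle x_i,\sigma y_F\rangle\qquad(0\le i\le d)\]
belong to $\Lambda$ and vanish at the trivial character.

Let $n>\max(4,\ord_p\Theta(1))$. By Lemma \ref{anticyclotomic} and Proposition \ref{heegner}, the function $f$ satisfies the hypothesis of Theorem \ref{identity}. We therefore obtain $\chi\in V$ with
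\begin{equation}\label{choice} f(\chi)\ne0,\qquad\ord_p\Theta(\chi)=\ord_p\Theta(1)\qquad\text{and}\qquad M_i(\chi)\in p^n\cO\ \text{ for all }i.\end{equation}
As $f(1)=0$, this character is non-trivial. We abbreviate $F_\chi$, $F'_\chi$, $A_\chi$ and $c(\chi)$ to $F$, $F'$, $A$ and $c$, and write $O(1)$ for quantities that are bounded independently of $n$ and $\chi$. Note that $[F:K]\le p^4$. The faithful characters $\chi'$ of $\Gal(F/K)$ are conjugate over $\QQ_p$, and so they all have the properties (\ref{choice}).

We first show that the Heegner point is highly divisible. Since the $x_i$ generate $X$ and $\langle gx,Y_{\chi'}\rangle=\chi'(g)\langle x,Y_{\chi'}\rangle$ for $g\in G$, one has $\langle x,Y_{\chi'}\rangle\in p^n\cO$ for every $x\in X$. So each coordinate $y$ of $Y_{\chi'}$ with respect to a $\ZZ_p$-basis of $\cO$ satisfies $\kappa(y\otimes p^{-n})=0$. By (\ref{descent}), (\ref{notorsion}) and the injectivity of the usual Kummer map, $y$ lies in $p^n(E(F)\otimes\ZZ_p)$. We now consider the element
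\begin{equation}\label{b} b:=(1-\tau)y_F=[F:K]^{-1}\sum_{\chi'}(1-\chi'(\tau)^{-1})Y_{\chi'}\end{equation}
of $A(K)\otimes\ZZ_p$. As $(E(F)/A(K))\otimes\ZZ_p$ embeds in the torsion-free module $E(F')\otimes\ZZ_p$, it follows that $b\in p^{n-4}(A(K)\otimes\ZZ_p)$.

Let $\delta$ generate $\Gal(F/K)$, and set $\Delta:=\det\bigl(h_F(\delta^ib,\delta^jb)\bigr)_{0\le i,j<r}$. By (\ref{b}), the $\delta^ib$ are obtained from the $Y_{\chi'}$ by an invertible matrix that lies in a finite set. In addition, $h(Y_{\chi'},Y_{\chi''})=0$ unless $\chi'\chi''=1$. Thus $\Delta$ is the product of $\prod_{\chi'}f(\chi')$ and a non-zero number from a finite set. In particular, $\Delta\ne0$ and $A(K)$ is infinite. Proposition \ref{selmer}(ii) and (\ref{choice}) now show that $\Sha(A/K)[p^\infty]$ has bounded order, and so (\ref{bsd}) holds for $A$ over $K$.

We take $S$ to be the set of places of $K$ above $\Sigma\cup\{v\}$. Each $L(E/K,\chi',s)$ has a simple zero at $s=1$, so that $A(K)$ has rank $r$. Its Euler factors at $S$ are independent of $\chi'$ and are finite and non-zero at $s=1$. Proposition \ref{heegner}(ii) therefore gives
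\begin{equation}\label{one} \ord_p\Delta=\ord_p\bigl(|v|^{rc}L_S^*(A)\bigr)+O(1).\end{equation}
On $A(K)$ the pairing $h_F$ is the height pairing of a polarisation, and so its determinant on a basis is an integer multiple of $\Reg(A)$. The divisibility of $b$ thus implies that
\begin{equation}\label{two} \ord_p\Delta\ge2r(n-4)+\ord_p\Reg(A).\end{equation}

It remains to estimate $\Omega_S(A)$. The sequence $0\to A\to\Res_{F/K}E\to\Res_{F'/K}E\to0$ is exact on Lie algebras, and extends to an exact sequence of abelian schemes outside $S$. Choosing compatible measures, we find that
\[ \Omega_S(A)=\frac{\Omega_S(\Res_{F/K}E)}{\Omega_S(\Res_{F'/K}E)}\prod_{w\in S}\bigl[E(F'\otimes_KK_w):\mathrm{Norm}\,E(F\otimes_KK_w)\bigr].\]
The indices are equal to $1$ above $\Sigma$, and are at most $e^2$ above $v$ by Lemma \ref{local}(iii). We compute $\Omega_S(\Res_{F/K}E)$ over $F$, using the N\'eron measures. The product of the local volumes depends only on $[F:K]$, since the places above $\Sigma$ split and each of the two places above $v$ contributes $e/|v|$. The Lie algebra of the N\'eron model over $F$ is the pull-back of the corresponding line bundle $\mathcal{N}$ over $K$, and so the inverse of the covolume is $q^{[F:K]\deg\mathcal{N}+1-g_F}$, where $g_F$ is the genus. The same holds for $F'$, and the conductor-discriminant formula gives $g_F-g_{F'}=r(g_K-1)+rc\deg v$. Hence
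\begin{equation}\label{three} \ord_p\bigl(|v|^{rc}\Omega_S(A)\bigr)=O(1).\end{equation}

From (\ref{bsd}), (\ref{one}), (\ref{three}) and the bound on $\Sha(A/K)[p^\infty]$ we obtain
\[ \ord_p\Delta\le\ord_p\Reg(A)+O(1).\]
For large $n$ this contradicts (\ref{two}). Thus $E(K)$ is infinite, and Theorem \ref{main} is proved. \qed

\subsubsection{The proof of Corollary \ref{cor}}

The Brauer group of the minimal elliptic surface of $E$ is isomorphic to $\Sha(E/k)$, and its finiteness is equivalent to the Tate conjecture for the surface (see \cite{tate} and \cite{milne75}). Claim (i) therefore follows from Theorem \ref{main}.

For claim (ii) we use Achenjang's theorem \cite{achenjang} that the average order of the $2$-Selmer group of an elliptic curve over $k$ is at most $1+2\zeta_k(2)\zeta_k(10)$. It implies that the curves for which this order is at least $4$ have upper density at most $\frac23\zeta_k(2)\zeta_k(10)$. All other curves have $s(E/k)\le1$, and so Theorem \ref{main} applies to them. \qed

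\begin{remark} By (\ref{inequalities}), a curve of analytic rank at most one has $s(E/k)\le1$. Theorem \ref{main} therefore strengthens the result of \cite{qiu} on elliptic curves of analytic rank one. In cohomological terms, the additional content is that the generalised eigenspace of Frobenius that computes $\ord_{s=1}L(E/k,s)$ in crystalline cohomology is never a single Jordan block of size greater than one.
\end{remark}

\begin{remark} Over number fields, converse theorems are often deduced from a main conjecture. In characteristic $p$, Tan, Trihan and Tsoi \cite{ttt} have proved a main conjecture over $\ZZ_p^d$-extensions for ordinary semistable curves, under a hypothesis on $\mu$-invariants. Our argument needs no such result, because Theorem \ref{identity} allows us to work with one character at a time. Congruences between ring class twists of finite order are also central to \cite{oa}, where the characters are tamely ramified and the contradiction comes from theta lifts to unitary groups (see \cite{bt}).
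\end{remark}

\end{document}
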